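\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\DC}{{\rm DC}_{\tau,\gamma}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Localization at every phase]{Localization at Every Phase for Schr\"odinger Operators on $\Z^d$ with Generic Analytic or Gevrey Quasi-periodic Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quasi-periodic Schr\"odinger operators on $\Z^d$ whose potential is defined on a torus of arbitrary dimension. For an open and dense set of analytic or Gevrey potentials, for every Diophantine frequency and for \emph{every} phase, we prove Anderson and dynamical localization for all small couplings outside a set of Hausdorff dimension zero. The proof is a multi-scale analysis in which double resonances and level crossings are removed by varying the coupling constant alone.
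\end{abstract}
\maketitle

\section{Introduction and main results}

Let $d,b\ge1$. This paper deals with the quasi-periodic (QP) operator
\begin{equation}\label{model}
H(\theta,\e)=\e\Delta+v(\theta+\omega x)\delta_{x,y},\quad x\in\Z^d,
\end{equation}
where $\Delta(x,y)=\delta_{\|x-y\|_1,1}$ and $v:\T^b\to\R$. The coupling $\e$ is real, the phase is $\theta\in\T^b=\R^b/\Z^b$, and the frequency $\omega$ is a $b\times d$ matrix in the compact set
$$\DC=\big\{\omega\in[0,1]^{b\times d}:\ \|\omega x\|_{\T}\ge\gamma|x|^{-\tau}\text{ for all }x\in\Z^d\setminus\{0\}\big\}.$$
Here $\tau,\gamma>0$, $|x|=\max_i|x_i|$, and $\|\cdot\|_\T$ is the distance to $\Z^b$. This setting contains the one-phase operators on $\Z^d$ ($b=1$), the multi-frequency operators on $\Z$ ($d=1$), and the models of \cite{BGS02,Bou07} ($b=d$, $\omega$ diagonal). We have two goals.
\begin{itemize}
\item We prove localization at a \emph{prescribed} Diophantine frequency and a \emph{prescribed} phase, under two non-degeneracy conditions on $v$.
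\item We show that the potentials covered form an open and dense set.
\end{itemize}

A localization theorem is called \emph{arithmetic} if it describes the admissible $\omega$ and $\theta$ explicitly. Localization for cosine-like potentials on $\Z$ goes back to Sinai \cite{Sin87} and Fr\"ohlich--Spencer--Wittwer \cite{FSW90}, and Jitomirskaya \cite{Jit99} obtained the arithmetic theorem for the supercritical almost Mathieu operator. On $\Z^d$, arithmetic theorems are due to Ge--You \cite{GY20} for the cosine and to Cao--Shi--Zhang \cite{CSZ23} for even $C^2$-cosine like potentials. For such potentials each level set is a pair $\pm\theta$, so that resonances can be read off from $\|\omega x\|_\T$ and $\|2\theta+\omega x\|_\T$.

A general potential has no such structure. Bourgain--Goldstein \cite{BG00}, Bourgain--Goldstein--Schlag \cite{BGS02}, Bourgain \cite{Bou07} and Jitomirskaya--Liu--Shi \cite{JLS20} fix the phase and remove a non-explicit set of frequencies. The absence of an arithmetic theorem for general analytic potentials, even on $\Z$, was pointed out in \cite{CSZ23} and is our starting point. When $b=1$, one can instead fix a Diophantine frequency and remove a set of phases. This was done by Eliasson \cite{Eli97} for pure point spectrum on $\Z$, by Cao--Shi--Zhang \cite{CSZ26} for Anderson localization on $\Z^d$, and by Ge--Jitomirskaya \cite{GJ26} on $\Z$ throughout the regime of positive Lyapunov exponent. In these works the removed phases are defined through the spectral problem itself. Chulaevsky \cite{Chu11} treats general dynamics by varying infinitely many parameters in the potential.

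Here we remove neither Diophantine frequencies nor phases, for any $d$ and $b$.

\subsection{Main results}
\subsubsection{Arithmetic version of localization}
Fix weights $\lambda_k\ge c\exp\big((\log(1+|k|))^{300}\big)$, $k\in\Z^b$, and let $X$ be the Banach space of real functions on $\T^b$ with
$$\|v\|_X=\sum_k\lambda_k|\hat v_k|<\infty.$$
The choice $\lambda_k=e^{|k|}$ gives analytic functions, and $\lambda_k=e^{|k|^{1/s}}$ gives Gevrey functions of any order $s>1$.

\begin{thm}\label{main}
Given $\tau,\gamma$, there is an open and dense set $\mathcal V\subset X$ such that each $v\in\mathcal V$ admits $\e_0>0$ with the following property. For every $\omega\in\DC$ and every $\theta\in\T^b$ there is a set $\mathcal E=\mathcal E(v,\omega,\theta)$ of Hausdorff dimension zero such that, for all $\e\in[-\e_0,\e_0]\setminus\mathcal E$:
\begin{itemize}
\item {\rm({\bf Anderson localization})} $H(\theta,\e)$ has simple pure point spectrum, and every eigenfunction satisfies $|u(x)|\le C_u\e_0^{|x|/3}$.
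\item {\rm({\bf Dynamical localization})} For every $s>0$,
$$\sup_{t\in\R}\sum_{x\in\Z^d}(1+|x|)^s\,|\langle e^{itH(\theta,\e)}\delta_0,\delta_x\rangle|<\infty .$$
\end{itemize}
\end{thm}

\begin{rem}
To our knowledge the theorem is new even for $d=b=1$. Neither exceptional set can be dropped. For $d=b=1$ and even $v$, a dense $G_\delta$ set of phases has no eigenvalues at any $\e\neq0$ \cite{JS94}. For $d=b=1$, any analytic $v$ and each fixed $\e\ne0$, a dense $G_\delta$ set of phases has no eigenvalues \cite[footnote 1]{GJ26}. In that case $\mathcal E$ is therefore dense for generic $\theta$. The theorem is perturbative, and it does not cover even potentials or potentials that are only $C^2$.
\end{rem}

\subsubsection{The non-degeneracy conditions}
Let $\Lambda_R(x)=\{y\in\Z^d:|y-x|\le R\}$ and $\Lambda_R=\Lambda_R(0)$. Write $H_\Lambda$ for the restriction of $H$ to $\Lambda$, and put $P_R(\theta)=\det(E-H_{\Lambda_R}(\theta,\e))$. For polynomials $p,\tilde p$ in $E$, with $p$ monic, $\Res(p,\tilde p)$ is the product of the values of $\tilde p$ at the roots of $p$. We use two conditions on a real analytic potential.
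\begin{itemize}
\item[\bf(A)] For some $h>0$ it extends holomorphically to $\{|\im\theta|<2h\}$, and it is non-constant on every germ of a complex algebraic curve in this strip.
\item[\bf(B)] For all large $R$, all $\omega\in\DC$, all $\theta,\theta'\in\T^b$ with $\theta'-\theta\notin\omega\Lambda_{2R}$ and all unit vectors $\xi\in\R^b$, the two polynomials in $\e$
$$\Res\big(P_R(\theta),P_R(\theta')\big),\qquad \Res\big(P_R(\theta),\partial_\xi P_R(\theta)\big)$$
vanish at $\e=0$ to order at most $R^{1/4}$.
\end{itemize}
For $b=1$, {\bf(A)} just says that the potential is not constant.

\begin{thm}\label{crit}
Let $v_0\in X$ be real analytic and satisfy {\bf(A)} and {\bf(B)}. Then there is $\e_0>0$ such that the conclusion of Theorem \ref{main} holds for all $v$ with $\|v-v_0\|_X<\e_0$.
\end{thm}

\begin{thm}\label{typ}
Let $g$ be a random real Fourier series whose sine and cosine coefficients are independent and uniformly distributed in intervals centered at $0$, so short that $g$ is entire. For every real analytic $v$, the potential $v+g$ almost surely satisfies {\bf(A)} and {\bf(B)}.
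\end{thm}

These two results imply Theorem \ref{main}. Indeed, let $\mathcal V$ be the union of the balls in Theorem \ref{crit}. It is dense because trigonometric polynomials are dense in $X$ and $\|g\|_X$ can be made arbitrarily small. If $X$ consists of analytic functions, $\mathcal V$ is also prevalent in the sense of \cite{HSY92}.

\subsection{Strategy of the proof and relation to earlier work}
\subsubsection{The coupling as the only parameter}
The derivative $\partial_\e H=\Delta$ has no sign, and to first order at $\e=0$ it does not move a simple eigenvalue. We use instead that, for generic $v$, finitely many Rayleigh--Schr\"odinger coefficients distinguish any two eigenvalue branches. This is condition {\bf(B)}, which is in the spirit of Takens' embedding theorem \cite{Tak81}. We derive it from an elementary cone argument, of the kind used in discrete unique continuation \cite{LZ22}, applied to orders of vanishing in $\e$.

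The separation is carried to all scales by Cartan's estimate for local resultants, viewed as functions of $\e$. Resultants in the phase or frequency variable were used in \cite{Eli97,GS11,CSZ26}, and our estimate for pairs of boxes has the form introduced in \cite{DK89}. Since all pairs of phases must be treated, including nearly equal ones, we propagate at the same time the absence of level crossings and a lower bound on each directional derivative of the eigenvalues.

\subsubsection{Counting the resonant sites}
A resultant built from $m$ resonant sites has $m^2$ factors. The usual sublinear bound $m\le N^{1-c}$ in a box of size $N$ is therefore too weak. We obtain $m\le N^{1/100}$ for every Diophantine frequency by running the Cartan scheme of \cite{BGS02} along algebraic curves, and then counting by the determinant method of Bombieri--Pila and Pila--Wilkie \cite{BP89,PW06} (see \cite{Hab18} for points near a set). A lattice point count for planar sets without long line segments was used earlier by Bourgain--Kachkovskiy \cite{BK19}.

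\subsection{Organization of the paper}
Tools are collected in \S\ref{pre}. The Green's function estimates are proved in \S\ref{green}, and the separation of eigenvalues in \S\ref{sep}. Theorem \ref{crit} follows in \S\ref{al}--\S\ref{dl}, and Theorem \ref{typ} is proved in \S\ref{gen}. The Appendix contains the proof of the counting lemma.

\section{Preliminaries}\label{pre}

Until the end of \S\ref{dl}, $v_0$ is as in Theorem \ref{crit}. We write $q=\e_0$ and assume
$$\|v-v_0\|_X<q,\quad \omega\in\DC,\quad \e\in[-q,q],\quad E\in I:=[-\|v_0\|_\infty-2,\|v_0\|_\infty+2].$$
The constants $C,c$ and the scales $N_0,\dots,N_3$ depend only on $b,d,\tau,\gamma,X,v_0$. The small number $q$ is chosen last.

For $Z\subset\C$, let $\mathfrak h(Z)$ be the infimum of the total diameter of a cover of $Z$ by discs. It is subadditive. It bounds the diameter of a connected set and the measure of a subset of $\R$.

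\begin{lem}[Cartan, {\cite[Lecture 11]{Lev96}}]\label{cartan}
Let $f$ be holomorphic on the disc $\D(z_0,2r)$ with $|f|\le1$. Assume $|f(z_1)|\ge e^{-K}$ for some $|z_1-z_0|\le r$ and $K\geq1$. Then for $T>0$,
$$\mathfrak h\{z:\ |z-z_0|\le r,\ |f(z)|\le e^{-T}\}\le Cre^{-cT/K}.$$
\end{lem}

A \emph{$D$-curve} is a set $\Gamma=\{\zeta\in\C^b:F_{ij}(\zeta_i,\zeta_j)=0\text{ for all }i<j\}$, where the $F_{ij}$ are non-zero complex polynomials of degree at most $D$. For $b=1$ this means $\Gamma=\C$. Such a set has dimension at most one, and its translates are $D$-curves. After normalization the $F_{ij}$ range over a compact set.

The \emph{complexity} of a semi-algebraic set is the sum of the degrees of the polynomials whose signs define it. The next lemma is proved in the Appendix.

\begin{lem}\label{count}
There are $D$ and $C_0$, depending only on $b,d,\tau,\gamma$, with the following property. Let $N\ge2$ and let $A\subset[0,1]^b$ be semi-algebraic of complexity $B\geq1$. Assume that every path in $A$ which lies on a $D$-curve has diameter at most $N^{-C_0}$. Then for all $\theta\in\T^b$ and $\omega\in\DC$,
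$$\#\{x\in\Lambda_N:\ \theta+\omega x\in A+\Z^b\}\le C_0B^{C_0}N^{1/200}.$$
\end{lem}

We fix this $D$. Given a $D$-curve $\Gamma$, take a linear form $z$ which is non-constant on each of its one-dimensional components. Then $\Gamma\cap\{z=0\}$ is finite. After rescaling, we can complete $z$ to linear coordinates $(z,z')\in\C\times\C^{b-1}$ such that
$$U=\{|z|<2,\ |z'|<1\}\subset\{|\zeta|<h\},\qquad \Gamma\cap\{|z|\le2,\ |z'|=1\}=\emptyset .$$
The last condition is open in the $F_{ij}$, so finitely many coordinate systems serve all $D$-curves. We fix such a finite family. The part $\mathcal C$ of the one-dimensional components of $\Gamma$ inside the corresponding $U$ is called the \emph{test curve} of $\Gamma$.

The map $z:\mathcal C\to\D(0,2)$ is proper. Hence it is a branched covering, with at most $M=M(b,D)$ sheets. The product of a holomorphic function over the fibers, with multiplicities, is holomorphic in $z$; we call it the \emph{fiber product}. Each coordinate on $\mathcal C$ is a root of a monic polynomial of degree at most $M$ with bounded holomorphic coefficients. Consequently,
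\begin{equation}\label{holder}
\diam Y\le C(\diam z(Y))^{1/M}\quad\text{for connected }Y\subset\mathcal C\cap\{|z|\le3/2\}.
\end{equation}

\begin{lem}\label{init}
For every test curve $\mathcal C$ and all $\theta\in\R^b$, $E\in I$, $0<t<1$,
$$\mathfrak h\{z(\zeta):\ \zeta\in\mathcal C,\ |z(\zeta)|\le1,\ |v_0(\theta+\zeta)-E|\le t\}\le Ct^c .$$
\end{lem}
\begin{proof}
Let $f$ be the fiber product of $v_0(\theta+\cdot)-E$. By Lemma \ref{cartan}, it suffices to bound $\max_{|z|\le1}|f|$ from below uniformly. If no such bound exists, take a sequence along which the maximum tends to zero, $U$ is fixed, and $F_{ij}$, $\theta \bmod \Z^b$, $E$ converge. Over each $|z|\le1$, the limiting $D$-curve has a point $\zeta\in\overline U$ with $v_0(\theta+\zeta)=E$. These uncountably many points accumulate at a smooth point of a one-dimensional component, which contradicts {\bf(A)}.
\end{proof}

\section{Green's function estimates}\label{green}

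We extend $v$, and hence $H$, to complex phases by
$$v(\theta)=\sum_{|k|\le1/|\im\theta|}\hat v_ke^{2\pi ik\cdot\theta}.$$
The symbol $v_0$ continues to denote the holomorphic extension. Let $v_K$ be the Fourier truncation of $v$ to $|k|\le K$. For real $\theta_0$, $|\theta-\theta_0|\le1$ and $|\im\theta|\le y<1$, we have
\begin{equation}\label{ext}
|v(\theta)-v(\theta_0)|\le C|\theta-\theta_0|,\qquad |v(\theta)-v_{1/y}(\theta)|\le Ce^{-|\log y|^{300}}.
\end{equation}
A \emph{rectangle} is a product of intervals of $\Z$, possibly infinite. Put
$$\sigma_N(\theta)=\min_{Q\subset\Lambda_N\text{ rectangle}}\|(H_Q(\theta,\e)-E)^{-1}\|^{-1},$$
with the value $0$ if one of the inverses does not exist. To a scale $N$ we attach
$$\ell=\ell(N)=\lfloor(\log N)^{20}\rfloor,\quad L=\lfloor N^{1/4}\rfloor,\quad y_N=e^{-N^{1/50}},\quad \mu_N=\tfrac12+N^{-1/20}.$$

\subsection{Induction hypothesis}
The following statements are meant for all $\e\in[-q,q]$ and $E\in I$.
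\begin{itemize}
\item[\bf(H1)$_N$] For every test curve $\mathcal C$ and every real $\theta$,
$$\mathfrak h\{z(\zeta):\zeta\in\mathcal C,\ |z(\zeta)|\le1,\ |\im\zeta|\le y_N,\ \sigma_N(\theta+\zeta)\le4e^{-\sqrt N}\}\le e^{-N^{1/10}}.$$
\item[\bf(H2)$_N$] If $|\im\theta|\le y_N$ and $\sigma_N(\theta)\ge e^{-\sqrt N}$, then for every rectangle $\Omega\ni0$ and every $u:\Omega\to\C$,
$$|u(0)|\le q^{\mu_N(N+1)}\max_{\Omega\cap\Lambda_{N+1}}|u|+e^N\max_{\Omega\cap\Lambda_N}|(H_\Omega-E)u|.$$
\item[\bf(H3)$_N$] For real $\theta$, at most $N^{1/100}$ sites $x\in\Lambda_N$ are \emph{singular}, meaning that $\sigma_\ell(\theta+\omega x)\le2e^{-\sqrt\ell}$.
\end{itemize}

\begin{thm}\label{G}
There are $N_0<N_1$ such that, for all small $q$, {\bf(H1)$_N$} and {\bf(H2)$_N$} hold for $N\ge N_0$, and {\bf(H3)$_N$} holds for $N\ge N_1$.
\end{thm}

We take $N_0$ large, and then $N_1$ so large that $\ell,L\ge N_0$ and the inequalities in \S\ref{step} hold for $N\ge N_1$.

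First we reduce {\bf(H2)$_N$} to a homogeneous problem. Let $Q=\Omega\cap\Lambda_N$ and let $f$ be the restriction of $(H_\Omega-E)u$ to $Q$. Put $u_0=u-(H_Q-E)^{-1}f$, the last vector being extended by zero. Then $|u(0)-u_0(0)|\le e^N\max|f|$, we have $u_0=u$ off $Q$, and $(H_\Omega-E)u_0=0$ on $Q$. The bound on $\sigma_N$ gives
\begin{equation}\label{poisson}
\max_{\Omega\cap\Lambda_t}|u_0|\le e^{2\sqrt N}\max_{x\in\Omega,\,|x|=t+1}|u_0(x)|\qquad(0\le t\le N).
\end{equation}
It remains to prove
\begin{equation}\label{hom}
|u_0(0)|\le q^{\mu_N(N+1)}\max_{\Omega\cap\Lambda_{N+1}}|u|.
\end{equation}

\subsection{The initial scales}
Let $N_0\le N<N_1$. For $|\im\theta|\le y_N$ we have $|v(\theta)-v_0(\theta)|\le e^{-N}+Cq$. So, for small $q$, each $\zeta$ in {\bf(H1)$_N$} satisfies $|v_0(\theta+\omega x+\zeta)-E|\le5e^{-\sqrt N}$ for some $x\in\Lambda_N$. Lemma \ref{init} gives the bound $CN^de^{-c\sqrt N}$, which proves {\bf(H1)$_N$}.

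Single sites are rectangles. So in {\bf(H2)$_N$}, the value of $|u_0|$ at a site of $Q$ is at most $2dqe^{\sqrt N}$ times its largest value at a neighbor. Iterating $N+1$ times and using \eqref{poisson}, we obtain \eqref{hom} for small $q$, since $\mu_N<1$.

\subsection{The inductive step}\label{step}
Let $N\ge N_1$, and assume {\bf(H1)} and {\bf(H2)} at the scales $\ell$ and $L$.

\begin{proof}[Proof of {\bf(H3)$_N$}]
Let $K=\exp(\ell^{1/200})=N^{o(1)}$. For $x\in\Lambda_\ell$, replace $v(\theta+\omega x)$ by $v_K(\theta+\omega x)$, and then by its Taylor polynomial in $\theta$ of degree $CK$. The error on $[0,1]^b$ is below $e^{-\ell}$. Let $A\subset[0,1]^b$ be the set where the resulting version of $\sigma_\ell$ is at most $3e^{-\sqrt\ell}$. Within $[0,1]^b$,
$$\{\sigma_\ell\le2e^{-\sqrt\ell}\}\subset A\subset\{\sigma_\ell\le4e^{-\sqrt\ell}\}.$$
Sylvester's criterion for the matrices $(H_Q-E)^2-9e^{-2\sqrt\ell}$ shows that $A$ is semi-algebraic of complexity $N^{o(1)}$.

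Consider a non-constant path in $A$ which starts at $\theta$ and lies on a $D$-curve $\Gamma$. Translate it by $-\theta$. Until it leaves a fixed small ball around $0$, it stays in the part $|z|\le1$ of the test curve of $\Gamma-\theta$. By {\bf(H1)$_\ell$} and \eqref{holder}, this portion has diameter at most $Ce^{-\ell^{1/10}/M}\le N^{-C_0}$. So the path never leaves the ball, and Lemma \ref{count} applies.
\end{proof}

We record three consequences of {\bf(H3)$_N$} and {\bf(H2)$_\ell$}.

\begin{lem}\label{few}
For real $\theta$ and a rectangle $Q\subset\Lambda_N$, at most $N^{1/100}$ singular values of $H_Q-E$ are smaller than $e^{-2\ell}$.
\end{lem}
\begin{proof}
Let $u$ vanish at the singular sites. Applying {\bf(H2)$_\ell$} where $|u|$ is maximal gives $\|u\|_\infty\le2e^\ell\|(H_Q-E)u\|_\infty$. Hence $\|(H_Q-E)u\|\ge e^{-2\ell}\|u\|$, and the min-max principle concludes.
\end{proof}

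\begin{lem}\label{cut}
Given real $\theta,\e_*,E_*$, there is $t\in[N/2,3N/4]$ with the following property. Let $|\e-\e_*|,|E-E_*|\le e^{-\ell}$, let $\Omega$ be $\Lambda_t$ or $\Z^d$, and let $u:\Omega\to\C$. Then
$$\|(H-E)(u1_{\Lambda_t})\|\le q^{N^{0.9}}\max_{\Omega\cap\Lambda_N}|u|+e^N\max_{\Omega\cap\Lambda_N}|(H_\Omega-E)u|.$$
\end{lem}
\begin{proof}
Choose $t$ so that no site with $\big||x|-t\big|\le N^{0.95}$ is singular at $(\e_*,E_*)$. At $(\e,E)$ these sites still have $\sigma_\ell\ge e^{-\sqrt\ell}$. For $|x|\in\{t,t+1\}$, iterating {\bf(H2)$_\ell$} across this shell gives
$$|u(x)|\le q^{N^{0.95}/3}\max_{\Omega\cap\Lambda_N}|u|+2e^\ell\max_{\Omega\cap\Lambda_N}|(H_\Omega-E)u|.$$
Only these values of $u$ enter the boundary terms of $(H-E)(u1_{\Lambda_t})$.
\end{proof}

\begin{lem}\label{shell}
Let $|\im\theta|\le y_N$, let $\Omega\ni0$ be a rectangle, and let $(H_\Omega-E)u=0$ on $\Omega\cap\Lambda_N$. Put $a(t)=\max\{|u(x)|:x\in\Omega,\ t\le|x|\le t+1\}$. If
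\begin{equation}\label{mono}
a(s)\le q^{-N^{3/4}}a(t)\qquad(0\le s\le t\le N),
\end{equation}
then $a(0)\le q^{\mu_N(N+1)+N^{3/4}}a(N)$.
\end{lem}
\begin{proof}
We may assume $a(0)>0$, so that all $a(t)$ are positive. Call $t\le N-\ell-1$ \emph{free} if no site with $|x|\in\{t,t+1\}$ is singular for $\re\theta$. All but $3N^{1/100}$ integers in $[0,N]$ are free. By \eqref{ext} and {\bf(H2)$_\ell$}, each free $t$ has some $t'\in[0,N]$ with
\begin{equation}\label{walk}
|t'-t|\le\ell+1,\qquad a(t)\le q^{\mu_\ell(\ell+1)}a(t').
\end{equation}
Let $w=\lceil N^{0.8}\rceil$, and let $[\alpha,\beta]$ be a maximal run of free integers with $\beta\ge\alpha+w$. Iterate \eqref{walk} from $t=\alpha+w$. Since $a(t)>0$, the iteration leaves the run at some $t'$, and $a(t)\le q^{\mu_\ell|t'-t|}a(t')$. The case $t'<\alpha$ contradicts \eqref{mono}, because $\mu_\ell w>N^{3/4}$. So $\beta<t'\le\beta+\ell+1$, and $t'$ precedes the starting point in the next such run.

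We chain these inequalities, passing from one run to the next by \eqref{mono}. There are at most $4N^{1/100}$ runs, so $a(0)\le q^{\mu_\ell N-N^{0.9}}a(N)$. Finally, $(\mu_\ell-\mu_N)N\ge N^{0.95}$.
\end{proof}

\begin{proof}[Proof of {\bf(H2)$_N$}]
By \eqref{poisson}, $u_0$ satisfies \eqref{mono} and $a(N)\le q^{-N^{3/4}}\max_{\Omega\cap\Lambda_{N+1}}|u|$. Lemma \ref{shell} gives \eqref{hom}.
\end{proof}

\begin{proof}[Proof of {\bf(H1)$_N$}]
Put $r=e^{-N^{1/100}}$. Fix $|z_0|\le1$ and a rectangle $Q\subset\Lambda_N$. Let $\mathcal C'$ be a connected component of the part of $\mathcal C$ over $\D(z_0,2r)$ which meets $\{|\im\zeta|\le y_N\}$. It is a branched covering of this disc. By \eqref{holder}, $\theta+\mathcal C'$ lies within $y_N+Cr^{1/M}\le y_L$ of a real point $\theta_0$.

Let $T(\zeta)$ be the matrix $H_Q(\theta+\zeta,\e)-E$ with $v$ replaced by $v_{1/y_L}$. It is holomorphic, and by \eqref{ext} the replacement costs at most $Ce^{-L^6}\le e^{-N}$ on $\mathcal C'$. Let $s_1(\zeta)\le s_2(\zeta)\le\cdots$ be its singular values.

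Since $|\Lambda_N|e^{-L^{1/10}}<r$, there is $z_1$ with $|z_1|\le1$ and $|z_1-z_0|\le r$ which avoids the sets in {\bf(H1)$_L$} for all the phases $\theta+\omega x$, $x\in\Lambda_N$. At each $\zeta\in\mathcal C'$ over $z_1$, {\bf(H2)$_L$} applies at every site of $Q$. The argument of Lemma \ref{few} then gives $s_1(\zeta)\ge e^{-2L}$.

Let $m=\min(|Q|,\lfloor N^{1/100}\rfloor)$. By Lemma \ref{few} at $\theta_0$, each $s_j$ with $j>m$ stays on $\mathcal C'$ within $Cy_L$ of a constant which is at least $e^{-2\ell}$. Since $N^de^{2\ell}y_L\ll1$, the product of these $s_j$ is constant on $\mathcal C'$ up to a factor $2$. So a constant multiple $g$ of $\det T$ satisfies
$$(s_1/C)^m\le|g|\le\min(1,s_1)\quad\text{on }\mathcal C'.$$
Its fiber product $f$ has $|f|\le1$ and $|f(z_1)|\ge e^{-CmL}$, while $|f(z(\zeta))|\le s_1(\zeta)$. By Lemma \ref{cartan},
$$\mathfrak h\{z(\zeta):\ \zeta\in\mathcal C',\ |z(\zeta)-z_0|\le r,\ s_1(\zeta)\le5e^{-\sqrt N}\}\le Ce^{-cN^{0.24}}.$$
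We sum over at most $M$ components, $CN^{2d}$ rectangles and $Cr^{-2}$ centers $z_0$. This gives {\bf(H1)$_N$} and completes the proof of Theorem \ref{G}.
\end{proof}

\section{Elimination of double resonances and level crossings}\label{sep}

All phases are real from now on. A \emph{$\delta$-mode} of $H$ at energy $E$ is a finitely supported real unit vector $\psi$ with $\|(H-E)\psi\|\le\delta$. The operator here acts on the whole lattice, so states created by the boundary of a box play no role. Put
$$\delta_N=q^{N^{1/2}},\qquad \rho_N=\delta_N^3,\qquad \eta_N=q^{N^{0.7}}.$$
We call $\theta,\theta'$ \emph{$N$-apart} if $\|\theta'-\theta-\omega x\|_\T\ge\rho_N$ for all $x\in\Lambda_{4N}$. For a unit vector $\xi$, let $W=\partial_\xi H(\theta,\e)$ be the derivative in the phase. We define two compact subsets of $[-q,q]$.
\begin{itemize}
\item $\e\in\mathcal R_N(\theta,\theta')$ if, at some common energy, both $H(\theta,\e)$ and $H(\theta',\e)$ have $\eta_N$-modes supported in $\Lambda_N$.
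\item $\e\in\mathcal D_N(\theta,\xi)$ if, at some energy, $H(\theta,\e)$ has either two orthogonal $\delta_N$-modes supported in $\Lambda_{10N}$, or one such mode with $|\langle\psi,W\psi\rangle|\le\delta_N$.
\end{itemize}

\begin{thm}\label{S}
There is $N_2$ such that, for small $q$, all $N\ge N_2$ and all $\theta,\theta',\xi$,
$$\mes\mathcal D_N(\theta,\xi)\le qe^{-N^{1/10}},$$
and the same bound holds for $\mathcal R_N(\theta,\theta')$ if $\theta,\theta'$ are $N$-apart.
\end{thm}

We take $N_2\ge N_1$ large, and then $N_3$ so large that $L\ge N_2$ and the inequalities in \S\ref{glue}--\S\ref{window} hold for $N\ge N_3$.

\subsection{Resultants}
Suppose that $\e$ belongs to one of the two sets, with energy $E$. Let $\Lambda$ be a box containing the modes of $H(\theta,\e)$ in question. Let $p$ be the monic polynomial whose roots $E_a$ are the eigenvalues of $H_\Lambda(\theta,\e)$ in some interval containing $[E-\delta_N^{1/2},E+\delta_N^{1/2}]$, and let $\psi_a$ be corresponding orthonormal eigenvectors. Define $\tilde p$ in the same way for $\theta'$, possibly with another box. Let $m$ bound both degrees.

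The energy of an $\eta_N$-mode is within $\eta_N$ of a root. Thus
\begin{equation}\label{r1}
\e\in\mathcal R_N\ \Longrightarrow\ |\Res(p,\tilde p)|\le C^{m^2}\eta_N.
\end{equation}
Let $\partial p$ be the derivative of $p$ at $s=0$ when $H_\Lambda$ is replaced by $H_\Lambda+sW$. By first order perturbation theory,
\begin{equation}\label{formula}
|\Res(p,\partial p)|=\prod_{a\ne a'}|E_a-E_{a'}|\ \prod_a|\langle\psi_a,W\psi_a\rangle|,
\end{equation}
both sides being zero if $p$ has a multiple root. Either two roots lie within $\delta_N^{1/2}$ of $E$, or all $\delta_N$-modes at $E$ supported in $\Lambda$ are within $2\delta_N^{1/2}$ of $\pm\psi_a$ for a single $a$. Therefore
\begin{equation}\label{r2}
\e\in\mathcal D_N\ \Longrightarrow\ |\Res(p,\partial p)|\le C^{m^2}\delta_N^{1/2}.
\end{equation}

\subsection{The initial scales}
Let $N_2\le N<N_3$ and $S=(10N)^{1/4}$, so that $\sqrt N\ge4S$. In this subsection constants may depend on $N_3$.

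Consider a compact family of polynomials of bounded degree, each vanishing at $0$ to order at most $S$. Every polynomial $f$ of bounded degree close to the family has a derivative of order at most $S$ which is bounded away from zero on a fixed interval around $0$. The standard sublevel estimate gives, for small $q$,
\begin{equation}\label{sub}
\mes\{|\e|\le q:\ |f(\e)|\le C\delta_N^{1/2}\}\le C'\delta_N^{1/(2S)}\le C'q^2\le qe^{-N^{1/10}}.
\end{equation}
By {\bf(B)} and $\|v-v_0\|_X<q$, this applies to $\Res(P(\theta),\partial_\xi P(\theta))$ with $P=P_{10N}$. Together with \eqref{r2}, it bounds $\mathcal D_N$.

Now let $\theta,\theta'$ be $N$-apart. Suppose first that $\theta'=\theta+\omega k+\alpha$ with $k\in\Lambda_{4N}$ and $\rho_N\le|\alpha|\le s_0$, where $s_0$ is small and independent of $q$. The polynomial
$$f=\Res\Big(P(\theta),\frac{P(\theta+\alpha)-P(\theta)}{|\alpha|}\Big)=|\alpha|^{-|\Lambda_{10N}|}\prod_{a,a'}\big(E_a(\theta)-E_{a'}(\theta+\alpha)\big)$$
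is within $Cs_0$ of $\Res(P(\theta),\partial_{\alpha/|\alpha|}P(\theta))$, so it obeys \eqref{sub}. With the eigenvalues in increasing order, the factors with $a=a'$ are $O(|\alpha|)$. If $\e\in\mathcal R_N$, translating the mode of $H(\theta',\e)$ by $k$ shows that some factor is at most $2\eta_N$. Hence $|f(\e)|\le C\eta_N/\rho_N\le C\delta_N$.

The remaining triples $(\omega,\theta,\theta')$ lie in a compact set on which $\theta'-\theta\notin\omega\Lambda_{2N}$. There we use {\bf(B)} with $R=N$, together with \eqref{r1} and \eqref{sub}.

\subsection{Separation at an admissible coupling}\label{glue}
Let $N\ge N_3$ and assume Theorem \ref{S} at the scale $L$. We treat two cases together.

\smallskip\noindent
{\bf Case D.} We estimate $\mathcal D_N(\theta,\xi)$. Put $\theta'=\theta$ and $n=20N$.

\smallskip\noindent
{\bf Case R.} We estimate $\mathcal R_N(\theta,\theta')$, where $\theta,\theta'$ are $N$-apart. Put $n=2N$. By the Diophantine condition there is at most one representation
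\begin{equation}\label{rep}
\theta'=\theta+\omega k+\alpha\pmod{\Z^b},\qquad k\in\Lambda_{5N},\quad|\alpha|<\rho_L.
\end{equation}
If it exists and $\alpha\ne0$, put $\xi=\alpha/|\alpha|$. Otherwise take any $\xi$.

\smallskip
Call $\e\in[-q,q]$ \emph{admissible} if it lies in none of the sets
$$\mathcal D_L(\theta+\omega x,\xi),\quad \mathcal R_L(\vartheta+\omega x,\vartheta'+\omega y)\qquad(x,y\in\Lambda_n,\ \vartheta,\vartheta'\in\{\theta,\theta'\}),$$
where only $L$-apart pairs are listed. The other couplings have measure at most
\begin{equation}\label{adm}
CN^{2d}qe^{-L^{1/10}}<r:=qe^{-N^{1/100}}.
\end{equation}
A \emph{sharp mode} is a $q^{N^{0.9}}$-mode supported in $\Lambda_n$.

\begin{lem}\label{key}
Let $\e$ be admissible.
\begin{itemize}
\item[\bf(a)] Every sharp mode of $H(\theta,\e)$ has $|\langle\psi,W\psi\rangle|\ge\delta_L/2$. The energies of two orthogonal ones differ by at least $\eta_L/2$.
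\item[\bf(b)] In {\bf Case R}, the energies of a sharp mode of $H(\theta,\e)$ and a sharp mode of $H(\theta',\e)$ differ by at least $\rho_N^2$.
\end{itemize}
\end{lem}
\begin{proof}
Call $x$ a \emph{peak} of a sharp mode $\psi$ if $|\psi(x)|\ge q^{L^{0.8}}$. The part of $\psi$ off its peaks has norm at most $CN^dq^{L^{0.8}}\le\eta_L$. In particular, peaks exist. Applying Lemma \ref{cut} at scale $L$ around a peak $x$ and normalizing, we get an $(\eta_L/2)$-mode at the same energy, supported in $\Lambda_L(x)$.

Let $\psi,\psi'$ be sharp modes for phases $\vartheta,\vartheta'\in\{\theta,\theta'\}$, with peaks $x,y$ and energies $|E-E'|\le\eta_L/2$. By admissibility, $\vartheta+\omega x$ and $\vartheta'+\omega y$ are not $L$-apart, that is,
\begin{equation}\label{center}
\|\vartheta'-\vartheta-\omega(x-y+z)\|_\T<\rho_L\quad\text{for some }z\in\Lambda_{4L}.
\end{equation}
If $\vartheta=\vartheta'$, the Diophantine condition forces $y=x+z$. Taking $\psi'=\psi$, we see that all peaks of a sharp mode are within $4L$ of each other.

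Now let $\vartheta=\theta$. The normalized restriction of $\psi$ to $\Lambda_{10L}(x)$ is a $C\eta_L$-mode within $2\eta_L$ of $\psi$. Since $\e\notin\mathcal D_L(\theta+\omega x,\xi)$, the first claim of {\bf(a)} follows. For the same reason:
\begin{itemize}
\item[$(*)$] if $t\le\delta_L$, two $t$-modes of $H(\theta,\e)$ at $E$ supported in $\Lambda_{10L}(x)$ agree, up to sign, within $Ct/\delta_L$.
\end{itemize}
Indeed, the component $\phi$ of one orthogonal to the other has $\|(H-E)\phi\|\le2t$, so $\|\phi\|<2t/\delta_L$. If also $\vartheta'=\theta$, all peaks of $\psi'$ lie in $\Lambda_{4L}(x)$, and $(*)$ gives $\psi'=\pm\psi+O(\eta_L/\delta_L)$. Thus $\psi,\psi'$ are not orthogonal, which completes {\bf(a)}.

For {\bf(b)}, let $\vartheta=\theta$, $\vartheta'=\theta'$, and suppose $|E-E'|<\rho_N^2$. By \eqref{center}, the representation \eqref{rep} holds with $k=x-y+z$. The translate $\varphi=\psi'(\cdot-k)$ is a $q^{N^{0.9}}$-mode of $H(\theta+\alpha,\e)$ at $E'$, with all its peaks in $\Lambda_{8L}(x)$. Its normalized restriction to $\Lambda_{10L}(x)$ is a $C\rho_L$-mode of $H(\theta,\e)$ at $E$. So $(*)$ gives $\varphi=\pm\psi+O(\delta_L^2)$.

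In particular the supports of $\varphi$ and $\psi$ meet, so $|k|\le4N$. Since $\theta,\theta'$ are $N$-apart, $|\alpha|\ge\rho_N$. Finally,
\begin{align*}
(E'-E)\langle\psi,\varphi\rangle&=\big\langle\psi,(H(\theta+\alpha,\e)-H(\theta,\e))\varphi\big\rangle+O(q^{N^{0.9}})\\
&=\pm|\alpha|\big(\langle\psi,W\psi\rangle+O(\delta_L^2)\big)+O(q^{N^{0.9}}).
\end{align*}
By {\bf(a)}, $|E-E'|\ge\rho_N\delta_L/4>\rho_N^2$, a contradiction.
\end{proof}

\subsection{Completion of the inductive step}\label{window}
Put $\ell=\ell(n)$ and $m=\lfloor n^{1/100}\rfloor$. Fix $\e_*\in[-q,q]$ and $E_*\in I$. Let $\Lambda=\Lambda_t$ be given by Lemma \ref{cut} at scale $n$, so that $\Lambda_{n/2}\subset\Lambda\subset\Lambda_n$.

By Lemma \ref{few}, there is a circle centered at $E_*$, with radius between $e^{-2\ell}/4$ and $e^{-2\ell}/2$, which encloses at most $m$ eigenvalues of $H_\Lambda(\theta,\e_*)$ and stays at distance at least $e^{-3\ell}$ from the spectrum. For complex $|\e-\e_*|\le2r$ and $|s|\le e^{-4\ell}$, the matrix $H_\Lambda(\theta,\e)+sW$ has no eigenvalue on this circle. The monic polynomial $p$ whose roots are the enclosed eigenvalues is therefore holomorphic in $(\e,s)$. Define $\tilde p$ likewise for $\theta'$, with its own box and circle. At $s=0$, put
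$$f(\e)=\Res(p,\tilde p)\ \text{ in {\bf Case R}},\qquad f(\e)=e^{-4\ell m}\Res(p,\partial p)\ \text{ in {\bf Case D}}.$$
Then $|f|\le1$ on $\D(\e_*,2r)$; in {\bf Case D} this uses Cauchy's estimate in $s$.

By \eqref{adm} there is an admissible $\e_1$ with $|\e_1-\e_*|\le r$. By Lemma \ref{cut}, the eigenvectors of the enclosed eigenvalues at $\e_1$ are sharp modes. Lemma \ref{key} and \eqref{formula} give, in the two cases respectively,
$$|f(\e_1)|\ge\rho_N^{2m^2}\ge q^{N^{0.53}},\qquad |f(\e_1)|\ge e^{-4\ell m}(\eta_L/2)^{m^2}\ge q^{N^{0.2}}.$$
Suppose that a real $\e$ with $|\e-\e_*|\le r$ lies in $\mathcal R_N$, respectively $\mathcal D_N$, with an energy $|E-E_*|\le e^{-2\ell}/8$. Then \eqref{r1} and \eqref{r2} give $|f(\e)|\le q^{N^{0.69}}$, respectively $|f(\e)|\le q^{N^{0.49}}$. By Lemma \ref{cartan}, these $\e$ have measure at most $Cre^{-cN^{0.16}}$. Summing over $Cq/r$ values of $\e_*$ and $Ce^{2\ell}$ values of $E_*$ gives at most $qe^{-N^{1/10}}$. This proves Theorem \ref{S}.\qed

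\section{Arithmetic version of Anderson localization}\label{al}

Fix $\omega\in\DC$ and $\theta\in\T^b$. Let $\mathcal D_N'$ be the set of $\e\in[-q,q]$ for which, at some energy, the restriction of $(H-E)^2$ to $\Lambda_{10N}$ has two eigenvalues not exceeding $\delta_N^2$. It is contained in $\mathcal D_N(\theta,\xi)$ for any $\xi$. Put
$$\mathcal E_N=\mathcal D'_N\cup\bigcup_{\substack{x,y\in\Lambda_{N^2}\\|x-y|>4N}}\mathcal R_N(\theta+\omega x,\theta+\omega y),\qquad\mathcal E=\limsup_{N\to\infty}\mathcal E_N.$$
For large $N$ all these pairs are $N$-apart, so $\mes\mathcal E_N\le N^Ce^{-N^{1/10}}$.

A box supports a $\delta$-mode exactly when the restriction of $(H-E)^2-\delta^2$ to it has a non-positive eigenvalue. By Descartes' rule, the number of such eigenvalues is determined by the signs of the coefficients of the characteristic polynomial. Thus $\mathcal E_N$ is the projection of a semi-algebraic subset of the $(\e,E)$-plane of complexity $N^C$. It therefore consists of at most $N^C$ intervals \cite{BPR06}. Since $\sum_NN^Ce^{-\kappa N^{1/10}}<\infty$ for every $\kappa>0$, the set $\mathcal E$ has Hausdorff dimension zero.

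Let $\e\in[-q,q]\setminus\mathcal E$ and $E\in I$. Let $u$ be a real, polynomially bounded solution of $Hu=Eu$ with $u(x_0)=1$. For large $N$, Lemma \ref{cut} produces an $\eta_N$-mode at $E$ supported in $\Lambda_N(x_0)$. Hence, if $5N<|y|\le N^2$, no such mode is supported in $\Lambda_N(y)$. Define $a(t)$ as in Lemma \ref{shell}, but centered at $y$. Then
$$\|u1_{\Lambda_t(y)}\|\le\eta_N^{-1}\|(H-E)(u1_{\Lambda_t(y)})\|\le CN^d\eta_N^{-1}a(t)\qquad(0\le t\le N).$$
This implies \eqref{mono}, and so
$$|u(y)|\le q^{(N+1)/2}\max_{\Lambda_{N+1}(y)}|u|\qquad(5N<|y|\le N^2).$$
For large $|y|$, take $N=\lceil(2|y|)^{1/2}\rceil$ and iterate this inequality $\lfloor|y|/(N+1)\rfloor-6$ times. We obtain $|u(y)|\le q^{|y|/3}$. By Schnol's theorem the spectrum is pure point.

If an eigenvalue were multiple, the restrictions of two orthonormal eigenfunctions to $\Lambda_{10N}$ would show that $\e\in\mathcal D_N'$ for all large $N$. This proves the first assertion of Theorem \ref{crit}.

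\section{Dynamical localization}\label{dl}

We follow the counting argument of \cite[\S5]{CSZ23}. Let $\e\notin\mathcal E$, and take a large $N_*$ with $\e\notin\mathcal E_N$ for all $N\ge N_*$. Fix a real orthonormal eigenbasis. For $N\ge N_*$, let $J_N$ consist of its elements with $|u(0)|\ge q^{N^{0.8}}$.

Let $u\in J_N$, $n\ge N$ and $4n<|y|\le n^2$. Then $|u(y)|<q^{n^{0.8}}$, since otherwise Lemma \ref{cut} would give $\eta_n$-modes in both $\Lambda_n$ and $\Lambda_n(y)$. Choosing $n=\lceil|y|/4\rceil-1$, we get
$$|u(y)|\le q^{(|y|/5)^{0.8}}\qquad(u\in J_N,\ |y|>4N).$$
So $\sum_y(1+|y|)^s|u(y)|\le C_sN^{s+d}$, and at least half of the mass of $u$ lies in $\Lambda_{4N}$. By Bessel's inequality, $\#J_N\le2|\Lambda_{4N}|$. The quantity to be estimated is at most
$$\sum_u|u(0)|\sum_y(1+|y|)^s|u(y)|\le C_sN_*^{s+2d}+C_s\sum_{N>N_*}N^{s+2d}q^{(N-1)^{0.8}}<\infty .$$
This completes the proof of Theorem \ref{crit}.\qed

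\section{Genericity of the non-degeneracy conditions}\label{gen}

We first regard the values of the potential as free variables. For $V,W\in\R^{\Lambda_R}$, let $P_V=\det(E-\e\Delta_{\Lambda_R}-V)$, and let $\partial_WP_V$ be its derivative in the direction $W$. We write $\ord$ for the order of vanishing at $\e=0$.

\begin{lem}\label{codim}
For every $\nu\ge1$ there is $S$ such that, for all large $R$, the real algebraic sets
$$\{(V,V'):\ord\Res(P_V,P_{V'})>S\},\qquad\{(V,W):\ord\Res(P_V,\partial_WP_V)>S\}$$
have codimension at least $\nu$.
\end{lem}
\begin{proof}
Let $G$ be $\Lambda_R$ or the disjoint union of two copies of it, and let $V\in\R^G$. By Rellich's theorem \cite{Kat95}, $\e\Delta_G+V$ has eigenvalues $E_a(\e)$ and real orthonormal eigenvectors $\psi_a(\e)$ which are analytic in $\e$. We discard the $V$ with at most $|G|-\nu$ distinct entries, a set of codimension $\nu$. For the remaining $V$, each value is taken at most $\nu$ times, at most $2\nu$ entries are repeated, and at most $\nu^2$ pairs of entries are equal.

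\smallskip\noindent{\it Step 1.}
Let $\chi(\e)\in\C^G$ be analytic, with $\chi(0)\ne0$ and $(\e\Delta_G+V-E_a)\chi=O(\e^{\nu+1})$. We claim that
\begin{equation}\label{rank}
\Big\{W\in\R^G:\ \sum_xW_x\chi_x^2=O(\e^{2\nu})\Big\}\text{ has codimension at least }\nu.
\end{equation}
It suffices to find sites where $\ord\chi_x=0,1,\dots,\nu-1$, since no non-zero $W$ supported on them lies in this linear space.

Suppose that the order $j\in[1,\nu-1]$ is missing, and let $Y=\{x:\ord\chi_x<j\}\ne\emptyset$. If $x\in Y$ and $V_x\ne E_a(0)$, the equation at $x$ shows that some neighbor has smaller order. So $Y$ lies within distance $\nu$ of $\{x:V_x=E_a(0)\}$, and the first coordinate takes at most $\nu(2\nu+1)$ values on $Y$. For large $R$ we can therefore find $x\in Y$ and a sign such that $x'=x\pm e_1\in G$, while $x_1\pm1$ and $x_1\pm2$ are not among these values. In the equation at $x'$, the term $\e\chi_x$ has order at most $j$, and all other terms have order at least $j+1$. This contradiction proves \eqref{rank}.

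\smallskip\noindent{\it Step 2.}
Let $n(V,k)$ be the number of pairs $\{a,a'\}$ with $\ord(E_a-E_{a'})\ge k$. It is a semi-algebraic function of $V$, because for small $\e>0$ the branches are the ordered eigenvalues. Put $s=2\nu\cdot10^{\nu^2}$. We claim that $\{V:n(V,s)\ge1\}$ has codimension at least $\nu$.

Suppose not. By the pigeonhole principle applied to $k=2\nu\cdot10^i$, $0\le i\le\nu^2$, there are $k\ge2\nu$ and $n\ge1$ such that
$$Z=\{V:\ n(V,k)=n(V,10k)=n\}$$
has codimension less than $\nu$. Now $Z$ is the union over $j$ of its semi-algebraic subsets on which, for all $0<\e<1/j$, at least $n$ pairs of eigenvalues are within $\e^{9k}$. One of these subsets contains a smooth manifold of codimension less than $\nu$. Take a point $V$ of this manifold, a tangent vector $W$, and a curve $V+tW+O(t^2)$ in it.

At $V$ and for small $\e>0$, the eigenvalues form groups of diameter $O(\e^{10k})$ at mutual distances at least $\e^k$. Exactly $n$ pairs lie within groups. Put $t=\e^{3k}$. By first order perturbation theory, the eigenvalues issuing from the group of $E_a$ are
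$$E_a+t\lambda+O(t^2\e^{-k})=E_a+\e^{3k}\lambda+O(\e^{5k}),$$
where $\lambda$ runs over the eigenvalues of the compression of $W$ to the spectral subspace of that group. Different groups stay apart, so all pairs within groups must remain within $\e^{9k}$. Hence each compression is scalar up to $O(\e^{2k})$.

Take $a\ne a'$ in one group and put $\chi=\psi_a+i\psi_{a'}$. Then for every tangent vector $W$,
$$\sum_xW_x\chi_x^2=\langle\psi_a,W\psi_a\rangle-\langle\psi_{a'},W\psi_{a'}\rangle+2i\langle\psi_a,W\psi_{a'}\rangle=O(\e^{2k}).$$
This contradicts \eqref{rank}.

\smallskip\noindent{\it Step 3.}
Step 2 for two copies of $\Lambda_R$ gives $\ord\Res(P_V,P_{V'})\le\nu^2s$ outside a set of codimension $\nu$.

For the second resultant we use \eqref{formula} and take $G=\Lambda_R$. For $V$ outside a set of codimension $\nu$, the first product has order at most $2\nu^2s$. Fix such a $V$. By \eqref{rank}, all $W$ outside a set of codimension $\nu$ have $\ord\langle\psi_a,W\psi_a\rangle<2\nu$ for every $a$, and have fewer than $\nu$ zero entries. If $E_a(0)=V_x$ is not a repeated entry and $W_x\ne0$, this order is zero. So the second product has order at most $6\nu^2$, and we may take $S=2\nu^2s+6\nu^2$.
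\end{proof}

\begin{proof}[Proof of Theorem \ref{typ}]
Let $v$ be holomorphic for $|\im\theta|<2h$, and let $\mathcal T_K$ be the space of real trigonometric polynomials of degree at most $K$. We cover the failure of {\bf(A)} or {\bf(B)} by countably many events. They are projections of Borel sets, hence measurable. We show that each event is Lebesgue null in $v+\mathcal T_K$, for some $K$ independent of $v$. Conditioning on the higher Fourier coefficients of $g$ then proves the theorem.

\smallskip\noindent{\it Condition {\bf(B)}.}
Apply Lemma \ref{codim} with $\nu=bd+2b+1$, and fix a large $R$ with $R^{1/4}\ge S$. For large $K$, the values and gradients of $g\in\mathcal T_K$ can be prescribed at any $2|\Lambda_R|$ distinct points. So the map
$$(g,\omega,\theta,\theta')\mapsto\big((v+g)(\theta+\omega x),\ (v+g)(\theta'+\omega x)\big)_{x\in\Lambda_R}$$
is a submersion on the open set where all these points are distinct. This open set contains all parameters allowed in {\bf(B)}. The preimage of the first set in Lemma \ref{codim} is a finite union of manifolds of codimension greater than $bd+2b$, so its projection to $\mathcal T_K$ is null. The second resultant is treated in the same way, with parameters $(\omega,\theta,\xi)$ and $W_x=\partial_\xi(v+g)(\theta+\omega x)$.

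\smallskip\noindent{\it Condition {\bf(A)}.}
Every algebraic curve lies on a $D$-curve for some $D$. Fix $D$, let $n_D$ be the real dimension of the space of the $F_{ij}$, and put $J=n_D+2$. Suppose that $v+g$ is constant on a curve germ in the strip, contained in a $D$-curve $\Gamma$. Some coordinate $\zeta_i$ is non-constant on the germ. So the germ has points $\zeta^1,\dots,\zeta^J$ whose $i$-th coordinates $z_j$ are Gaussian rationals with distinct real parts modulo $1$, and such that $\zeta^j$ is isolated in $\Gamma\cap\{\zeta_i=z_j\}$.

Fix $i$ and the $z_j$; there are countably many choices. Each $\Gamma$ yields finitely many tuples of such isolated points. So all these tuples in the strip form a semi-algebraic set $Y$ of dimension at most $n_D$. For large $K$, the map $g\mapsto(\re g(\zeta^j))_j$ sends $\mathcal T_K$ onto $\R^J$, as one sees by interpolating in the $i$-th variable at the points $z_j,\bar z_j$. Over each stratum of $Y$, equality of the $J$ numbers $\re(v+g)(\zeta^j)$ thus defines a manifold of codimension $J-1>n_D$. Its projection to $\mathcal T_K$ is null.
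\end{proof}

\appendix
\section{Proof of Lemma \ref{count}}

We use the following facts about semi-algebraic sets in a space of fixed dimension.
\begin{itemize}
\item Projections, closures and Boolean operations increase the complexity at most polynomially. A set of bounded complexity splits into boundedly many cells, each projecting injectively to a coordinate space of its own dimension. Its connected components are uniformly definable. Two points of a component are joined in it by a path of bounded complexity, whose length is bounded if the set lies in a fixed cube. See \cite{BPR06}.
\item A set of complexity $B$ and dimension at most $j$ in a fixed cube is covered by the images of $C_rB^C$ maps defined on $(0,1)^j$, with $C^r$ norms at most $C_r$. This is the Yomdin--Gromov lemma in the form of Binyamini--Novikov \cite[Theorem 1]{BN19}.
\end{itemize}
We may assume that $N$ is large and $\theta\in[0,1]^b$. Define $\pi:\R^d\times\R^b\to\R^b$ by $\pi(p',p'')=\theta+N(\omega p'-p'')$, and let
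$$\mathcal P=\{p=(x,m)/N:\ x\in\Lambda_N,\ m\in\Z^b,\ \pi(p)\in A\}.$$
This set lies in a fixed cube. By the Diophantine condition,
\begin{equation}\label{apart}
|\pi(p)-\pi(\tilde p)|\ge cN^{-\tau}\qquad(p\ne\tilde p\in\mathcal P).
\end{equation}
We prove the following claim by induction on $k$. The case $k=d+b$ gives the lemma.

\smallskip\noindent{\bf Claim.}
\emph{For all $\beta,\kappa>0$ there are $D,C_0$ such that, if $A$ satisfies the hypothesis of the lemma with these constants, every semi-algebraic subset $Y$ of the cube with dimension at most $k$ and complexity at most $\beta$ contains at most $C_0B^{C_0}N^\kappa$ points of $\mathcal P$.}

\smallskip
Increasing $D$ and $C_0$ only strengthens the hypothesis. The case $k=0$ is clear. For $k\ge1$ we may assume that $Y$ is a $k$-dimensional cell, with an injective coordinate projection to $\R^k$. Let $Z$ be the boundary of $Y\cap\pi^{-1}(A)$ relative to $Y$. It has dimension less than $k$ and complexity at most $CB^C$.

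Let $J=\binom{n+k}{k}$ be the number of monomials of degree at most $n$ on $\R^k$, and let $r=\lceil6nk/\kappa\rceil$. Fix $n$ so large that $r^{k-1}\le J/2$, and put $\rho=N^{-3n}$.

\smallskip\noindent{\it Points within $\rho$ of $Z$.}
Cover the projection of $Z$ to $\R^k$ by $CB^C$ maps $\phi:(0,1)^{k-1}\to\R^k$ with bounded $C^r$ norms. Divide each domain into at most $CN^{\kappa/2}$ cubes of side at most $N^{-3n/r}$. On each cube, every monomial composed with $\phi$ is within $C\rho$ of a polynomial of degree less than $r$. These polynomials form a space of dimension at most $J/2$.

Take $J$ points of $N^{-1}\Z^k$ within $\rho$ of the image of one cube. The matrix of the values of the monomials at these points is within $C\rho$ of a bounded matrix of rank at most $J/2$. Its determinant is $O(N^{-3nJ/2})$ and belongs to $N^{-nJ}\Z$, so it vanishes. Therefore all such points lie on one hypersurface of degree at most $n$. The preimage of this hypersurface in $Y$ has dimension less than $k$ and bounded complexity. The induction hypothesis with $\kappa/2$ bounds the total contribution by $CB^CN^\kappa$.

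\smallskip\noindent{\it The other points.}
For $p\in Y$, let $U_p$ be the component containing $p$ of the intersection of $Y$ with the ball of radius $\rho$ around $p$. If $p\in\mathcal P$ is farther than $\rho$ from $Z$, then $\pi(U_p)\subset A$. Two points of $U_p$ are joined in it by a path of bounded complexity. The image of this path under $\pi$ lies on a $D$-curve if $D$ is large. Hence $p$ belongs to
$$Y'=\{p\in Y:\ \diam\pi(U_p)\le N^{-C_0}\}.$$
The complexity of $Y'$ is bounded independently of $N$, $A$ and $C_0$. Two points in one component of $Y'$ are joined in $Y'$ by a path of bounded length. Cut it into $O(1/\rho)$ pieces shorter than $\rho$. Each piece lies in the set $U_p$ of its starting point. So the images of the two points under $\pi$ are within $CN^{3n-C_0}$. If $C_0>3n+\tau$, then \eqref{apart} shows that each component of $Y'$ contains at most one point of $\mathcal P$. The number of components is bounded, and the claim follows.\qed

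\end{document}
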